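\documentclass[12pt]{article}

\usepackage{latexsym,amsfonts,amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mbox{\bf E}\,}
\newcommand{\Ree}{\mbox{Re}\,}
\newcommand{\Imm}{\mbox{Im}\,}
\newcommand{\dist}{\mbox{dist}}
\newcommand{\pa}{\partial}
\newcommand{\no}{\noindent}
\def\eps{\varepsilon}
\def\sem{\setminus}
\def\lin{\overline}
\def\vphi{\varphi}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]

\begin{document}
\title{\bf Oblique Explorers and Their Convergence to SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\kappa>2$ other than $4$ we construct a random exploration path on
a planar lattice, and prove that its driving function converges to that of
chordal SLE$_\kappa$. The path grows one step at a time. Its step
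probabilities come from a random walk that is pushed along the boundary of
the unexplored region. For $2<\kappa<4$, which includes $\kappa=8/3$, the path
is a self-avoiding path on the hexagonal lattice, and it converges to
SLE$_\kappa$ as a curve. The proof uses an exact martingale, which is a
discrete conformal map onto a wedge.
\end{abstract}

\section{Introduction}
Schramm introduced SLE in \cite{S} to describe the scaling limits of random
lattice paths. The family has one parameter $\kappa$. A basic question since
then has been which of its members arise from a lattice, and from what rule.

Convergence has been proved for a list of special values. The loop-erased
random walk and the Peano curve of the uniform spanning tree give $\kappa=2$
and $8$ \cite{LSW}. Percolation gives $\kappa=6$ \cite{Sm,CN}, and the Ising
model gives $\kappa=3$ and $16/3$ \cite{Ising}. The value $\kappa=4$ comes from
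the harmonic explorer \cite{SS}, from the discrete free field \cite{SS2}, and,
in a recent preprint, from Lipschitz surfaces \cite{OA}. Clusters of random
walk loop soups reach the range $8/3<\kappa\le 4$ through the conformal loop
ensembles \cite{Lupu}, although there the curves are not grown step by step.
Growth rules with a continuous parameter have been proposed, among them the
Laplacian-$b$ walk \cite{Law-b} and the overruled harmonic explorer
\cite{CMT}. As far as we know, their convergence is open apart from special
values. We know of no earlier lattice model with a proved SLE$_\kappa$ limit for
$2<\kappa<8/3$, or for general $\kappa>8$.

We recall the chordal Loewner equation; see \cite{Law}. A simple curve from
$0$ in the upper half-plane $\HH$, parametrized by capacity, determines
conformal maps $\vphi_t$ and a driving function $\xi$ with
$$\pa_t\vphi_t(z)=\frac{2}{\vphi_t(z)-\xi(t)},\quad \vphi_0(z)=z.$$
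Chordal SLE$_\kappa$ is the evolution driven by $\xi(t)=\sqrt\kappa B(t)$, where
$B$ is a standard Brownian motion. By It\^o's formula,
\begin{equation}
\big(-i(\vphi_t(z)-\xi(t))\big)^{\alpha},\qquad \alpha=1-4/\kappa,
\label{cont}
\end{equation}
is then a local martingale. As a function of $z$, it maps the unexplored
region onto a wedge of opening $|\alpha|\pi$. The wedge is convex when
$\kappa>2$.

Our starting point is Section 4 of Zhan's paper \cite{Zhan}. He found
martingales for annulus SLE$_4$ and SLE$_8$ that are conformal maps onto slit
polygonal regions. For $\kappa=4$ he turned the martingale into a candidate
lattice model, following Schramm and Sheffield \cite{SS}. For $\kappa=8$ the
polygon has slanted sides, and no model was given. In this paper we show that,
in a simply connected domain, slanted sides can be discretized exactly. This
produces a lattice model for every $\kappa>2$, $\kappa\ne4$, which we call the
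{\em oblique explorer}.

The model is easiest to describe when $\kappa<6$. As in the exploration of
percolation, the path crosses edges of the triangular lattice, with a left
vertex on one side and a right vertex on the other. Whenever it faces an
undecided vertex, it declares that vertex left or right. Consider the random
walk on the unexplored region that has rate $1$ along each edge and an
additional rate $\sqrt3|\cot(2\pi/\kappa)|$ along both boundary arcs. The push
is directed toward the target if $\kappa>4$, and away from it if $\kappa<4$.
The invariant measure of this walk, suitably defined at the tip, is the real
part of a discrete version of (\ref{cont}). There is exactly one bias for the
choice between left and right that makes it a martingale, and this bias is our
rule. For $\kappa\ge6$ we use the same rule after subdividing the sides of the
triangles. The rule does not depend on the mesh, and uses no continuum object.

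We prove that the driving function of the oblique explorer converges to
$\sqrt\kappa B(t)$, with no assumption on the regularity of the domain
(Theorem \ref{main}). With the loop-erased walk and the harmonic explorer, this
gives a lattice growth model for every $\kappa\ge2$. For $2<\kappa<4$ we also
prove that the curves converge uniformly (Theorem \ref{curves}).

Several ideas are borrowed. Choosing the step probabilities so as to create a
martingale is the idea of \cite{SS}. Reading off the driving function from a
martingale is the method of \cite{LSW}. Links between SLE, conformal maps onto
triangles and obliquely reflected walks were found by Dub\'edat
\cite{Dub1,Dub2}. Section 2 is guided by the square tilings of \cite{BSST},
and Section 5 uses the criterion of Kemppainen and Smirnov \cite{KS}.

\section{Discrete Holomorphic Functions with Values in a Wedge}
From now on we fix $\kappa>2$ with $\kappa\ne4$, and let
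$$\alpha=1-\frac4\kappa\in(-1,1),\qquad \gamma=\sqrt3\tan\frac{\alpha\pi}2.$$
So $\gamma$ has the sign of $\kappa-4$. We also fix an integer $m\ge1$ with
$m>\gamma$. The choice $m=1$ is allowed exactly when $\kappa<6$. Constants $c,C$
depend only on $\kappa$ and $m$ unless we say otherwise.

\subsection{Lattice Domains}
Take the triangular lattice with side $\delta$, and divide each side into $m$
equal pieces. We call the pieces {\em edges} and their endpoints
{\em vertices}. A {\em chord} is a simple arc that joins two vertices through
the interior of one triangle.

A {\em lattice domain} is a Jordan domain $D$ whose boundary consists of the
following pieces, in counterclockwise order:
\begin{itemize}
\item a sequence of {\em left chords} from a vertex $b$, the target, to a
vertex $p$;
\item the {\em gate}, from $p$ to a vertex $q$, which is an edge or a chord;
\item a sequence of {\em right chords} from $q$ back to $b$.
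\end{itemize}
The orientation gives each piece a start and an end. The vertices other than
$b$ on the first and last sequences are the left and right vertices. The
lattice cuts $D$ into {\em cells}, and we require that no cell be bordered by
more than one chord. The cell of a left (right) chord is a left (right) cell,
and both kinds are called side cells. A {\em corner} is a pair $(x,f)$, where
$f$ is a cell and $x$ is a vertex on $\pa f$.

The basic example is a polygon made of triangles. One boundary edge is the
gate, and every other boundary edge is doubled by a chord running just outside
it. We allow such two-sided cells to have zero width. They are treated like
any other cell.

The {\em foot} $f^\circ$ of a side cell $f$ is the endpoint of its chord that
is nearer to the gate if $\gamma>0$, and nearer to $b$ if $\gamma<0$. Here
``nearer'' refers to the order along the boundary. Let $u$ be a real function
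on the vertices in $\lin D$, and $v$ a real function on the cells. Put
$$F(x,f)=u(x)+iv(f)/\sqrt3$$
at each corner. We call $F$ {\em oblique} if two conditions hold. First, for
each edge inside $D$, directed from $x$ to $y$,
\begin{equation}
m(u(y)-u(x))=v(\mbox{cell on its left})-v(\mbox{cell on its right}).
\label{CR}
\end{equation}
Second,
\begin{equation}
v(f)=\gamma u(f^\circ)\ \mbox{ for left cells},\qquad
v(f)=-\gamma u(f^\circ)\ \mbox{ for right cells}.
\label{BC}
\end{equation}
The centers of adjacent triangles are at distance $\delta/\sqrt3$, so
(\ref{CR}) is the Cauchy--Riemann equation for $F$. If $u>0$, then (\ref{BC})
says that $\arg F(f^\circ,f)$ is $\alpha\pi/2$ on the left and $-\alpha\pi/2$
on the right. These are the boundary values of $\arg(-iz)^\alpha$ on the
negative and positive half-lines. Note that (\ref{BC}) does not involve the
direction of the boundary.

Let $\Delta u(x)=m\sum(u(y)-u(x))$, the sum being over the edges $xy$ inside
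$D$. Adding (\ref{CR}) around a vertex gives
\begin{equation}
\Delta u(x)=0\ \ (x\in D),\qquad \Delta u(x)=v(f_-)-v(f_+)\ \ (x\in\pa D),
\label{balance}
\end{equation}
where $f_-$ and $f_+$ are the cells of the boundary pieces that end and start
at $x$.

\subsection{Left and Right Moves}
We say that $D$ is {\em ready} if its gate is a chord, and the cell $f_0$ of
the gate is bounded by the gate and a path of edges $p=y_0,y_1,\dots,y_k=q$
with $k\ge2$ and $y_1,\dots,y_{k-1}\in D$. In this subsection $D$ is ready.

The {\em left move} removes a part of $f_0$, so that the gate is replaced by a
new left chord from $p$ to $y_{k-1}$ and a new gate, the edge $y_{k-1}q$. We
call the resulting lattice domain $D^L$. The {\em right move} is its mirror
image. It gives $D^R$, with the gate $py_1$ and a new right chord from $y_1$ to
$q$. Let $x_L$ and $x_R$ be the feet of the new side cells. Thus
$(x_L,x_R)=(y_{k-1},y_1)$ if $\gamma>0$, and $(x_L,x_R)=(p,q)$ if $\gamma<0$.

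Let $\cal V$ be the real vector space of oblique functions on $D$. For
$F\in\cal V$ let
$$A_L(F)=u(x_L)-v(f_0)/\gamma,\qquad A_R(F)=u(x_R)+v(f_0)/\gamma.$$
The restriction of $F$ to $D^L$ is oblique if and only if $A_L(F)=0$, and
likewise for $D^R$. The next three lemmas are stated for the left move. They
hold for the right move by reflection, which replaces $v$ by $-v$.

\begin{Lemma} There is exactly one $F^L\in\cal V$ with $A_L(F^L)=0$ and
$u(b)=1$, and it spans the kernel of $A_L$. It satisfies $u>0$, and
$u(y)\le Cu(x)$ whenever $x$ and $y$ lie on a common cell. \label{exist}
\end{Lemma}
{\bf Proof.} Suppose $u$ and the values of $v$ on the cells of the chords
satisfy (\ref{balance}). Since $D$ is simply connected, $v$ extends uniquely to
a solution of (\ref{CR}). So we only have to solve (\ref{balance}).

Think of $u$ as a distribution of mass that jumps along each edge at rate $m$.
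Then (\ref{balance}) says that the mass is in equilibrium if each chord, with
cell $f$, carries an additional current $v(f)$ from its end to its start. Now
insert (\ref{BC}) and $A_L=0$, and write $r=y_{k-1}$.

If $\gamma>0$, each left or right chord provides a jump of rate $\gamma$ in the
direction of $b$. The gate carries the current $\gamma u(r)$ from $q$ to $p$.
This adds a jump of rate $\gamma$ from $r$ to $p$, and lowers the rate from $r$
to $q$ to $m-\gamma>0$.

If $\gamma<0$, each left or right chord provides a jump of rate $|\gamma|$
directed away from $b$, and the gate provides a jump of rate $|\gamma|$ from
$p$ to $q$.

In both cases (\ref{balance}) is the equation for an invariant measure of an
irreducible finite Markov chain. Its solutions are the multiples of one
positive function. The total rate out of a vertex is at most $C$, and each edge
has rate at least $c$ in both directions. So equilibrium at $x$ gives
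$cu(y)\le Cu(x)$ for each neighbor $y$. A cell has at most $3m$ edges, which
gives the last claim. $\Box$

\vskip 3mm

Since $A_R(F^L)=u^L(x_R)+u^L(x_L)>0$, the functions $F^L$ and $F^R$ are
independent. As the kernel of $A_L$ is a line, they form a basis of $\cal V$.
Thus every $F\in\cal V$ satisfies
\begin{equation}
F=\frac{A_R(F)}{A_R(F^L)}F^L+\frac{A_L(F)}{A_L(F^R)}F^R.
\label{split}
\end{equation}
The next lemma will make the coefficients nonnegative.

\begin{Lemma} For $F=F^L$ we have $|v(f)|\le|\gamma|u(x)$ at every corner of
$D^L$. That is, $|\arg F|\le|\alpha|\pi/2$. \label{wedge}
\end{Lemma}
{\bf Proof.} We start with a minimum principle, valid for a solution of
(\ref{CR}) in any lattice domain. Let $(x,f)$ be a corner at which
$|\gamma|u-v$ is smallest. Follow $\pa f$ from $x$, keeping $f$ on the right.
Suppose the next piece is an edge $xy$ inside the domain, with the cell $f'$ on
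its left. Minimality gives $u(y)\ge u(x)$ and $v(f')\le v(f)$, and (\ref{CR})
forces equality in both. So $(y,f)$ and $(x,f')$ are minimizers too. The cells
are connected through edges. Repeating the step, we therefore reach a minimizer
$(x,f)$ such that $x$ is the end of a boundary piece of $f$. In the same way,
$|\gamma|u+v$ attains its minimum at a corner $(x,f)$ such that $x$ is the
start of a boundary piece of $f$.

The foot of a side cell $f$ is the end of its chord when $v(f)>0$, and the
start when $v(f)<0$. So by (\ref{BC}) the corners in question give nonnegative
values if the boundary piece is a left or right chord. It remains to check the
gate.

If $\gamma<0$, we apply the principle in $D$. Then $v(f_0)=-|\gamma|u(p)$, and
$p$ is the start of the gate, so the same check applies.

If $\gamma>0$, we apply it in $D^L$. Let $r=y_{k-1}$, and let $f'$ be the cell
of $D^L$ at its gate $rq$. We need
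\begin{equation}
-\gamma u(r)\le v(f')\le\gamma u(q). \label{gatecheck}
\end{equation}
Consider (\ref{balance}) in $D$. At a left or right vertex $x\ne q$ it reads
$\Delta u(x)=\gamma(u(x)-u(x'))$ for some vertex $x'$. Also $\Delta u(b)<0$ and
$\Delta u(q)=\gamma(u(r)+u(q))$. So at a minimum point of $u$ other than $q$ we
have $\Delta u\le0$, and all its neighbors are minimum points. Hence $q$ is a
minimum point, and
$$0\le m(u(r)-u(q))\le\Delta u(q)\le2\gamma u(r).$$
By (\ref{CR}), $v(f')=\gamma u(r)-m(u(r)-u(q))$. Since $m>\gamma$, both
inequalities in (\ref{gatecheck}) follow. $\Box$

\vskip 3mm

Apply the lemma at the endpoint of a chord that is not its foot. We see that
the foot always carries the smaller value of $u$. So $u$ is monotone along the
left vertices and along the right vertices. When $\gamma<0$ it increases from
$b$ toward the gate.

\begin{Lemma} Let $F=F^L$, $\lambda>0$ and $K\ge2$. Then
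$$\sum\Big(\frac{u(y)-u(x)}{u(x)}\Big)^2\le C\log K,$$
where the sum is over the directed edges $xy$ inside $D$ with
$\lambda\le u(x)\le K\lambda$. \label{energy}
\end{Lemma}
{\bf Proof.} For $t>0$ let $I(t)$ be the sum of $u(y)-u(x)$ over the edges with
$u(x)\le t<u(y)$. Add (\ref{balance}) over the set $\{u\le t\}$. The left side
is $mI(t)$. The right side is a sum of terms $\pm v(f)$, one for each chord
with exactly one endpoint in this set. By monotonicity there are at most three
such chords, counting the gate. For each of them $|v(f)|\le Ct$ by Lemma
\ref{exist}. So $I(t)\le Ct$. An edge with $u(x)<u(y)$ contributes
$(u(y)-u(x))^2/(u(x)u(y))$ to $\int I(t)t^{-2}dt$. The values of $u$ at
neighbors are comparable, so the sum in the lemma is at most
$$C\int_{\lambda/C}^{CK\lambda}I(t)t^{-2}dt\le C\log K.\quad\Box$$

\section{The Oblique Explorer and Its Martingale}
\subsection{Definition of the Explorer}
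We define lattice domains $D_0\supset D_1\supset\cdots$, all with the same
target $b$ and with an edge as the gate. For $n\ge1$ we also define an oblique
function $F_n=u_n+iv_n/\sqrt3$ on $D_n$.

Given $D_n$, let $f$ be the cell at its gate. If $b\in\pa f$, we stop.
Otherwise, follow $\pa f$ from the start of the gate to its end, the long way
round. By planarity, we meet all the left vertices on $\pa f$ before the right
ones. Let $p'$ be the last left vertex and $q'$ the first right vertex. The
part of $\pa f$ between them is a path of edges whose intermediate vertices lie
in $D_n$. There are two cases.

{\em Forced step.} If this path is a single edge, cut $D_n$ along it, and let
$D_{n+1}$ be the part that has $b$ on its boundary. The edge is the new gate,
and $F_{n+1}$ is the restriction of $F_n$.

{\em Random step.} Otherwise, cut $D_n$ along a chord from $p'$ to $q'$ in $f$,
and let $D$ be the part that has $b$ on its boundary. This domain is ready,
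with the chord as its gate. Let $F^L$ and $F^R$ be given by Lemma \ref{exist}.
We put
\begin{equation}
(D_{n+1},F_{n+1})=
\left\{\begin{array}{ll}
(D^L,F^L)&\mbox{with probability }A_R(F_n)/A_R(F^L),\\[1mm]
(D^R,F^R)&\mbox{with probability }A_L(F_n)/A_L(F^R).
\end{array}\right.
\label{rule}
\end{equation}
To start the process, we assume that the first step is not forced, and we make
it a left move.

Each $F_n$ is the restriction of some $F^L$ or $F^R$. So $u_n(b)=1$, and $F_n$
satisfies the conclusions of Lemmas \ref{exist}, \ref{wedge} and \ref{energy}
on $\lin{D_n}$. Let ${\cal F}_n$ be the $\sigma$-algebra of the first $n$
steps.

\begin{Proposition} The two numbers in (\ref{rule}) are nonnegative and add up
to $1$. For $n\ge1$, at every vertex and cell that is kept when $D_n$ is cut,
$$\EE[u_{n+1}|{\cal F}_n]=u_n,\qquad \EE[v_{n+1}|{\cal F}_n]=v_n.$$
\label{mart}
\end{Proposition}
{\bf Proof.} There is nothing to prove for a forced step. In a random step,
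the restriction of $F_n$ to $D$ lies in $\cal V$. The pairs $(x_L,f)$ and
$(x_R,f)$ are corners of $D_n$, so Lemma \ref{wedge} gives $A_L(F_n)\ge0$ and
$A_R(F_n)\ge0$. Now use (\ref{split}). Evaluating its real part at $b$ shows
that the coefficients add up to $1$. $\Box$

\vskip 3mm

The {\em oblique explorer} is the simple curve $\beta$ for which $\beta(n)$ is
the midpoint of the gate of $D_n$. Between times $n$ and $n+1$ it runs in the
cell $f$ and outside $D_{n+1}$. When the process stops, we join $\beta$ to $b$
inside $f$. Each step uses up an edge, so the process does stop.

Suppose $m=1$ and $D_0$ is a polygon. Then every side cell is two-sided, each
$D_n$ is a polygon, and $f$ is a triangle. A step is random exactly when the
third vertex of $f$ lies inside $D_n$, and the step makes this vertex left or
right. In this case we draw $\beta$ through the centers of the triangles. It is
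then a self-avoiding path on the hexagonal lattice.

\subsection{A Length--Area Estimate}
Let $U_n=D_0\sem\beta([0,n])$. The tip $\beta(n)$ and the target $b$ divide the
prime ends of $U_n$ into a left and a right boundary. It is convenient to
enlarge the side cells of $D_n$ so that the cells fill $U_n$.

A left or right vertex that is not on $\pa D_0$ is joined to $\beta$ by half of
the first gate that contained it. We call this half-edge its {\em rib}. A
vertex on $\pa D_0$ is its own rib. The ribs cut $U_n\sem D_n$ into pieces. A
piece between two consecutive ribs is added to the cell of the chord that joins
them. A piece between a rib and the present gate is added to the neighboring
side cell. Now the left cells cover the left boundary of $U_n$, and the right
cells cover the right boundary. Some enlarged cells are big. However, a path in
$U_n$ can pass from one cell to another only within distance $\delta$ of a
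common vertex. When we say that a path meets a cell, we mean the closure of the
enlarged cell.

\begin{Lemma} Fix $c_0>0$. For $n\ge1$, $\lambda>0$ and $K\ge2$, there is a
Borel function $\rho\ge0$ on $\C$ with $\iint\rho^2\le C\log K$ and the
following property, where $C$ may also depend on $c_0$. Let $\sigma$ be a path
of diameter at least $c_0\delta$ with $\int_\sigma\rho\le1$. Let $\sigma'$ be a
subpath that lies in $U_n$ except possibly for its ends, and meets $\lin{D_n}$.
Suppose some cell met by $\sigma'$ has a vertex with
$\lambda\le u_n\le K\lambda$. Then the oscillation of $\log F_n$ over the
corners of all cells met by $\sigma'$ is at most $\int_\sigma\rho$.
\label{LA}
\end{Lemma}
{\bf Proof.} Write $u=u_n$ and $F=F_n$. For large constants $C_1$ and $C_2$ let
$$\rho(w)=\frac{C_2}\delta\sum\frac{|u(y)-u(x)|}{u(x)}.$$
The sum is over the directed edges $xy$ in $\lin{D_n}$ that lie within distance
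$4\delta$ of $w$ and have $\lambda/C_1\le u(x)\le C_1K\lambda$. Lemma
\ref{energy} gives the bound on $\iint\rho^2$. Each such edge within distance
$3\delta$ of $\sigma$ contributes at least
$C_2\min\{c_0,1\}|u(y)-u(x)|/u(x)$ to $\int_\sigma\rho$.

Start from a corner at the given vertex. Any corner of a cell met by $\sigma'$
can be reached by a chain of distinct corners, in which each move goes along or
across an edge within distance $3\delta$ of $\sigma$. Each edge is used at most
four times. By (\ref{CR}) and Lemma \ref{exist}, a move that uses $xy$ changes
$\log F$ by at most $C|u(y)-u(x)|/u(x)$. By Lemma \ref{wedge}, $u$ is
comparable to $|F|$. So, as long as $\log F$ has changed by at most $1$, the
next edge is counted in $\rho$. By induction along the chain, the total change
is at most $\frac12\int_\sigma\rho$ if $C_2$ is large. $\Box$

\vskip 3mm

We will combine the lemma with the usual consequence of the Cauchy--Schwarz
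inequality. If the paths $\sigma_s$ are the images of the vertical segments of
a rectangle of height $h$ under a conformal map, then
\begin{equation}
\int\Big(\int_{\sigma_s}\rho\Big)^2ds\le h\iint\rho^2. \label{CS}
\end{equation}

\section{Convergence of the Driving Function}
In this section $\phi$ is a conformal map from $D_0$ onto $\HH$ with
$\phi(\beta(0))=0$ and $\phi(b)=\infty$. We consider any sequence of lattice
domains and maps such that
\begin{equation}
\delta/\dist(\phi^{-1}(i),\pa D_0)\to0. \label{limit}
\end{equation}
After scaling we may assume that the distance in (\ref{limit}) is $1$. All
limits are taken along this sequence. By Beurling's estimate, connected subsets
of $D_0$ of diameter $O(\delta)$ have images under $\phi$ whose spherical
diameters tend to $0$ uniformly.

Let $\xi$ be the driving function of $\phi(\beta)$. Let $t_n$ be the capacity
time that corresponds to $\beta(n)$, and $\xi_n=\xi(t_n)$. The map
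$$G_n=\vphi_{t_n}\circ\phi-\xi_n$$
takes $U_n$ onto $\HH$, the left boundary onto the negative half-line, and the
right boundary onto the positive one. For a point $w$ inside a triangle of
$D_n$, we write $F_n(w)$ and $u_n(w)$ for the values at a corner of that
triangle, chosen by a fixed rule. Let $\Lambda_n=u_n(G_n^{-1}(i))$.

Fix $R\ge1$. The next two lemmas are deterministic. Their limits are uniform
over all $n\ge1$ and all possible histories with
\begin{equation}
\phi(\beta([0,n]))\subset\{|z|\le R\}. \label{bounded}
\end{equation}
Under (\ref{bounded}) we have $G_n(\phi^{-1}(z))=z+O(R)$. The set
$\pa D_n\sem\pa D_0$ lies in the cells visited by $\beta$. So
$\phi^{-1}(\{|z|>2R\})\subset D_n$ for small $\delta$. By Koebe's theorems, the
image under $G_n^{-1}$ of a compact connected subset of $\HH$ stays at a
distance from $\pa U_n$ that is bounded below. Since $\pa D_n$ is within
$\delta$ of $\pa U_n$, such an image is eventually covered by whole triangles
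of $D_n$.

\begin{Lemma} $F_n(G_n^{-1}(z))/\Lambda_n\to(-iz)^\alpha$, locally uniformly in
$\HH$. \label{shape}
\end{Lemma}
{\bf Proof.} Take any sequence of histories. After a translation and passing to
a subsequence, the maps $G_n^{-1}$ converge locally uniformly to a conformal
map. Away from the boundary, $u_n$ is linear on the sides of the triangles, and
is a positive harmonic function on the triangular lattice. By the discrete
Harnack inequality and gradient estimates \cite{ChS}, a further subsequence of
$u_n/\Lambda_n$ converges together with its difference quotients. By (\ref{CR})
and Lemma \ref{wedge}, we may assume that $v_n/\Lambda_n$ converges too. So
$F_n\circ G_n^{-1}/\Lambda_n$ tends to a holomorphic function $F$ on $\HH$ with
$\Ree F(i)=1$ and $|\arg F|\le|\alpha|\pi/2$.

Let $I$ be a compact interval in $(-\infty,0)$, and let $\eps>0$ be small.
Constants may now depend on $I$. Harnack's inequality gives
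$c\eps\le\Ree F(x+i\eps)\le C/\eps$ for $x\in I$. Apply Lemma \ref{LA} with
$\lambda=c\eps\Lambda_n/2$ and $K$ of order $\eps^{-2}$ to the paths
$\sigma_x=G_n^{-1}([x,x+i\eps])$. Each of them ends in a left cell, which has a
corner with $\arg F_n=\alpha\pi/2$. Hence
$$|\arg F_n(G_n^{-1}(x+i\eps))-\alpha\pi/2|\le\pi\int_{\sigma_x}\rho.$$
This is trivially true if the integral exceeds $1$. Using (\ref{CS}) and
passing to the limit, we get
$$\int_I|\arg F(x+i\eps)-\alpha\pi/2|^2dx\le C\eps\log(1/\eps).$$
So the bounded harmonic function $\arg F$ has boundary values $\alpha\pi/2$
almost everywhere on $(-\infty,0)$. Similarly they are $-\alpha\pi/2$ on
$(0,\infty)$. Thus $\arg F=\alpha\arg(-iz)$, and $F(z)=(-iz)^\alpha$. $\Box$

\vskip 3mm

The martingale $F_n$ is normalized at the single vertex $b$, near which the
boundary may be rough. We must show that this also fixes its size at
macroscopic distances. Note that $\Lambda_1$ is not random.

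\begin{Lemma} $\Lambda_n/\Lambda_1\to1$. \label{norm}
\end{Lemma}
{\bf Proof.} Fix a large $R'>10R$ and a small $\eps>0$. For $s\in[R',2R']$
consider the crosscut $\sigma_s=\phi^{-1}(\{se^{i\theta}:0\le\theta\le\pi\})$.
Since $|\alpha|<1$, the function $\Ree(-iz)^\alpha$ is comparable to
$|z|^\alpha$ on $\HH$. By Lemma \ref{shape}, on the part of $\sigma_s$ with
$\eps\le\theta\le\pi-\eps$, both $u_n/\Lambda_n$ and $u_1/\Lambda_1$ are
comparable to $(R')^\alpha$. Their ratio there is $1+O(R/R')+o(1)$.

Apply Lemma \ref{LA}, with bounded $K$, to $F_n$ and to $F_1$. By (\ref{CS}) in
logarithmic coordinates, we can choose $s$ so that both functions $\rho$ have
integral $O(\sqrt\eps)$ along the two remaining arcs of $\sigma_s$. Let $Y$ be
the set of vertices of the cells met by this $\sigma_s$. Then
\begin{equation}
\frac{u_n(y)}{u_1(y)}=\frac{\Lambda_n}{\Lambda_1}
\big(1+O(R/R')+O(\sqrt\eps)+o(1)\big),\qquad y\in Y. \label{ratio}
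\end{equation}

Let $X$ be the set of vertices that lie on the side of $\sigma_s$ containing
$b$ and are not in $Y$. For small $\delta$ we have $b\in X$. At the vertices of
$X$, the functions $u_n$ and $u_1$ satisfy the same equilibrium equations,
those in the proof of Lemma \ref{exist}. If $k(y,x)$ are the jump rates, it
follows that for $x\in X$
$$\frac{u_n(x)}{u_1(x)}=
\sum_y\frac{u_1(y)k(y,x)}{\sum_{y'}u_1(y')k(y',x)}\cdot\frac{u_n(y)}{u_1(y)}.$$
Only vertices $y\in X\cup Y$ appear here. By the maximum principle,
$u_n(b)/u_1(b)=1$ lies between the minimum and the maximum of $u_n/u_1$ on $Y$.
Now use (\ref{ratio}), and let $\delta\to0$, $\eps\to0$ and $R'\to\infty$ in
this order. $\Box$

\begin{Theorem} Let $\kappa>2$, $\kappa\ne4$, and let $m\ge1$ be an integer
with $m>\sqrt3\cot(2\pi/\kappa)$. Along any sequence satisfying (\ref{limit}),
the driving function $\xi$ of the oblique explorer converges in law to
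$\sqrt\kappa B(t)$, uniformly on compact time intervals. \label{main}
\end{Theorem}
{\bf Proof.} Fix $T$ and $L$. In this proof constants may depend on them. Let
$\tau$ be the first $n$ such that $t_n\ge T$ or
$\sup_{t\le t_n}|\xi(t)|\ge L$. A Loewner hull with $t\le T$ and
$\sup|\xi|\le L$ has radius $O(L+\sqrt T)$. So, for small $\delta$, the time
$\tau$ comes before the process stops, and (\ref{bounded}) holds for $n\le\tau$
with a fixed $R$. Beurling's estimate in $U_n$ shows that $t_{n+1}-t_n$ and the
oscillation of $\xi$ on $[t_n,t_{n+1}]$ tend to $0$, uniformly in $n<\tau$.

For a fixed $y>10R$ let
$$M_n=y^{-\alpha}F_n(\phi^{-1}(iy))/\Lambda_1,\qquad 1\le n\le\tau.$$
This is a martingale by Proposition \ref{mart}. We have
$\vphi_t(z)=z+2t/z+O(|z|^{-2})$ and $\alpha-1=-4/\kappa$. So Lemmas \ref{shape}
and \ref{norm} give
$$M_n=\Big(\frac{\vphi_{t_n}(iy)-\xi_n}{iy}\Big)^\alpha+o(1)
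=1+\frac{i\alpha\xi_n}y+\frac{2\alpha}{\kappa y^2}(\xi_n^2-\kappa t_n)
+O(y^{-3})+o(1).$$
Let $y\to\infty$ slowly enough, and put
$$X_n=\frac y\alpha\,\Imm M_n,\qquad Y_n=\frac{\kappa y^2}{2\alpha}(\Ree M_n-1).$$
These are martingales, and there are deterministic numbers $\eps\to0$ with
$$|X_n-\xi_n|\le\eps,\qquad|Y_n-(\xi_n^2-\kappa t_n)|\le\eps,
\qquad 1\le n\le\tau.$$
We may assume that $\eps$ also bounds the one-step changes of $t_n$ and $\xi_n$.

Let $V_n$ be the predictable quadratic variation of $X_n$, with $V_1=0$. Then
$\EE V_\tau\le C$. The martingale $N_n=X_n^2-V_n-Y_n$ satisfies
$$|N_n-(\kappa t_n-V_n)|\le C\eps.$$
Divide $[1,\tau]$ into blocks at the successive times when $t_n+V_n$ has grown
by at least $\sqrt\eps$. The expected number of blocks is $O(\eps^{-1/2})$, and
$N$ changes by $O(\sqrt\eps)$ over each block. By orthogonality of martingale
increments, $\EE(N_\tau-N_1)^2=O(\sqrt\eps)$. Doob's inequality now shows that
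$\max_{n\le\tau}|V_n-\kappa t_n|\to0$ in probability.

By the Skorokhod embedding \cite{HH}, we can write $X_n-X_1=B(S_n)$ for a
Brownian motion $B$ and stopping times $S_n$. The increments of $S_n$ have the
same conditional means as those of $V_n$. Since $X$ has steps $O(\eps)$, their
conditional second moments are at most $C\eps^2$ times these means. So
$\max_{n\le\tau}|S_n-V_n|\to0$ in probability. Therefore
$$\sup_{t\le t_\tau}|\xi(t)-B(\kappa t)|\to0\quad\mbox{in probability}.$$
If $L$ is large, then $\sup_{t\le T+1}|B(\kappa t)|<L-1$ with probability close
to $1$. So $t_\tau\ge T$ with probability close to $1$, and the theorem
follows. $\Box$

\section{The Case $\kappa<4$ and the Convergence of the Curves}
In this section we fix $2<\kappa<4$, so that $\gamma<0$. We take $m=1$ and let
$D_0$ be a polygon. Thus $\beta$ is a path on the hexagonal lattice, except for
its last segment, which goes straight to $b$.

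We use the following result from \cite[Proposition 2.6, Theorem 1.5 and
Corollary 1.7]{KS}. Consider a topological quadrilateral $Q$ in the slit domain
at a stopping time, with two opposite sides on the boundary of that domain. It
is called avoidable if it does not disconnect the tip from $b$. A crossing of
$Q$ joins its other two sides, and the modulus of $Q$ is the extremal length of
the crossings. Suppose there is $\ell_0$ such that, for every curve in a family
and every stopping time, each avoidable quadrilateral of modulus greater than
$\ell_0$ is crossed with conditional probability less than $1/2$. Then the
images of the curves under $\phi$ form a tight family. Moreover, if their
driving functions converge in law, then so do the curves, and the limit curve
has the limiting driving function.

This condition must be checked at all scales, including in passages that are
only a few triangles wide. There Lemma \ref{shape} is of no use. We use instead
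an exact comparison, which is a discrete form of Julia's lemma.

\begin{Lemma} Let $1\le n\le N$. There is a path of edges in $\lin{D_N}$ from
$b$ to an endpoint of the gate of $D_N$ along which $u_N\ge u_n$.
\label{Julia}
\end{Lemma}
{\bf Proof.} Let $d=u_N-u_n$, so $d(b)=0$. Work in the graph of all edges in
$\lin{D_N}$. Let $W$ be the component of $\{d\ge0\}$ that contains $b$, and
suppose it contains no endpoint of the gate. Let $Y$ be the component of the
complement of $W$ that contains the gate, and let $X$ be the complement of $Y$.
Every edge from $X$ to $Y$ goes from a vertex of $W$ to a vertex with $d<0$.
Hence $\sum_{x\in X}\Delta d(x)<0$, where $\Delta$ is taken in $D_N$.

Both $X$ and $Y$ are connected. So the boundary vertices in $X$ form an arc
around $b$. Let $f_R$ and $f_L$ be the right and left cells whose chords have
exactly one endpoint in $X$. These endpoints are the feet $f_R^\circ$ and
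$f_L^\circ$. They have neighbors in $Y$, so they lie in $W$. Both $F_N$ and
$F_n$ satisfy (\ref{CR}) in $D_N$. By (\ref{balance}) and (\ref{BC}),
$$\sum_{x\in X}\Delta u_N(x)=v_N(f_R)-v_N(f_L)
=|\gamma|\big(u_N(f_R^\circ)+u_N(f_L^\circ)\big).$$
For $F_n$ we use Lemma \ref{wedge} in place of (\ref{BC}), and get
$$\sum_{x\in X}\Delta u_n(x)=v_n(f_R)-v_n(f_L)
\le|\gamma|\big(u_n(f_R^\circ)+u_n(f_L^\circ)\big).$$
Thus $\sum_{x\in X}\Delta d(x)\ge|\gamma|(d(f_R^\circ)+d(f_L^\circ))\ge0$, a
contradiction. $\Box$

\begin{Lemma} There is $\ell_0=\ell_0(\kappa)$ such that, at any stopping time,
an avoidable quadrilateral of modulus $\ell>\ell_0$ is crossed with conditional
probability at most $1/3$. \label{cross}
\end{Lemma}
{\bf Proof.} By symmetry we assume that both boundary sides of $Q$ lie on the
left boundary. Represent $Q$ as the conformal image of $(0,\ell)\times(0,1)$.
The vertical segments give crosscuts $\sigma_s$, $0<s<\ell$, with both ends on
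the left boundary. Let $V_s$ be the region that $\sigma_s$ cuts off from the
tip and $b$. We orient the rectangle so that $V_s$ decreases in $s$. The end of
$\sigma_s$ that is nearer to $b$ along the boundary is called its outer end.

We will use the following consequence of (\ref{CS}), obtained by taking $\rho$
constant on a disc.
\begin{quote}
$(*)$ For a set $J$ of diameter $O(d)$, the values of $s$ such that $\sigma_s$
meets $J$ and has diameter at least $cd$ have total measure $O(1)$.
\end{quote}

{\em Reduction to the lattice scale.} We may assume that $Q$ can be crossed.
Let $z\in V_{\ell-1}$ be a point on a possible continuation of $\beta$. Let $d$
be the minimum of $\delta$ and the lengths of this continuation from the tip to
$z$ and from $z$ to $b$. By the geometry of the lattice, $z$ is at distance at
least $cd$ from the boundary, and a crosscut of diameter much smaller than $d$
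cannot separate $z$ from both the tip and $b$. So the crosscuts $\sigma_s$,
$s<\ell-1$, have diameter at least $cd$. If $d<\delta$, they all meet a piece
of the continuation of length $d$, and $(*)$ gives $\ell\le C$. So for large
$\ell$ they have diameter at least $c_0\delta$. By $(*)$ again, $\beta$ can
meet $\sigma_s$ before the next integer time only for $s\le C$. After
decreasing $\ell$ by a constant, we may therefore assume that the stopping time
is an integer $n\ge1$, and that every $\sigma_s$ has diameter at least
$c_0\delta$ and meets $\lin{D_n}$.

{\em The test vertex.} Go along the left boundary of $U_n$ from $b$ to the
outer end of $\sigma_{\ell/2}$. Let $x$ be the last vertex among $b$ and the
left vertices whose rib we pass, and let $\lambda=u_n(x)$. Let $T_k$ be the
triangle of $D_k$ at its gate. Let $N$ be the first time $k\ge n$ such that
either $T_k$ meets $V_{\ell/2}$, or the third vertex of $T_k$ is a left vertex
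strictly between $b$ and $x$. If there is no such time, $Q$ is not crossed. Up
to time $N$ the vertex $x$ stays on $\pa D_k$. By Proposition \ref{mart},
$u_k(x)$ stopped at $N$, or at the end of the process, is a positive
martingale. So it suffices to prove that, for large $\ell$, a crossing of $Q$
implies $u_N(x)>3\lambda$.

Suppose first that $T_N$ does not meet $V_{\ell/2}$. The next step is forced,
and the new gate starts at a vertex $r$ between $b$ and $x$. The rib of $r$ and
the left half of the new gate form a crosscut $J$ of $U_{N+1}$ of diameter at
most $\delta$. It separates $D_{N+1}$ from the outer ends of the $\sigma_s$
with $s>\ell/2$, and $\beta$ has not yet touched these crosscuts. If $Q$ is
crossed later, they all meet $J$. By $(*)$ this is impossible for large $\ell$.

Now suppose that $T_N$ meets $V_{\ell/2}$, and that $u_N(x)\le3\lambda$. Let
$\rho$ and $\rho'$ be the functions of Lemma \ref{LA} for $F_n$ and $F_N$, with
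the ranges $[\lambda/C_1,C_1\lambda]$ and $[\lambda/C_2,C_2\lambda]$. The
constants $C_1$ and then $C_2$ are chosen large. By (\ref{CS}) and $(*)$, if
$\ell$ is large there is $s<\ell/2$ such that $\sigma_s$ avoids $T_N$ and
$$\int_{\sigma_s}(\rho+\rho')<\min\{1,|\alpha|\pi\}.$$

Recall that $u_n$ increases along the left vertices toward the gate. So the
cell at the outer end of $\sigma_s$ has a vertex with $u_n\le\lambda$, and the
cell at the other end has a vertex with $u_n\ge\lambda$. Values on a common
cell are comparable. Hence some cell met by $\sigma_s$ has a vertex with
$u_n\in[\lambda/C_1,C_1\lambda]$. By Lemma \ref{LA}, $u_n\ge\lambda/C_3$ at all
vertices of the cells met by $\sigma_s$, where $C_3$ does not depend on $C_2$.

The union of $V_{\ell/2}$ and the interior of $T_N$ is a connected subset of
$U_N$. It reaches both the tip $\beta(N)$ and the outer end of
$\sigma_{\ell/2}$, and $\sigma_s$ separates it from $b$. So some subpath
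$\sigma'$ of $\sigma_s$ is a crosscut of $U_N$ that separates it from $b$. One
end of $\sigma'$ lies on the right boundary. The other lies on the left
boundary, between $b$ and the outer end of $\sigma_{\ell/2}$. By monotonicity,
the cell at this end has a vertex with $u_N\le u_N(x)\le3\lambda$. On the other
hand, $\sigma'$ meets the path of Lemma \ref{Julia}, so it meets a cell having
a vertex with $u_N\ge u_n\ge\lambda/C_3$.

Thus some cell met by $\sigma'$ has a vertex with
$u_N\in[\lambda/C_2,C_2\lambda]$. By Lemma \ref{LA}, the oscillation of
$\arg F_N$ over the cells met by $\sigma'$ is less than $|\alpha|\pi$. But the
two end cells are a left cell and a right cell, and at their feet $\arg F_N$
equals $\alpha\pi/2$ and $-\alpha\pi/2$. This contradiction shows that
$u_N(x)>3\lambda$. $\Box$

\begin{Theorem} Let $2<\kappa<4$. Along any sequence of polygons satisfying
(\ref{limit}), the image $\phi(\beta)$ of the oblique explorer on the hexagonal
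lattice converges in law to the chordal SLE$_\kappa$ trace in $\HH$ from $0$ to
$\infty$. The distance between two curves is the uniform spherical distance,
minimized over increasing parametrizations. \label{curves}
\end{Theorem}
{\bf Proof.} Lemma \ref{cross} is the hypothesis of the result quoted from
\cite{KS}, and Theorem \ref{main} gives the convergence of the driving
functions. $\Box$

\vskip 3mm

For example, $\gamma=-\sqrt3$ gives a self-avoiding path on the hexagonal
lattice whose scaling limit is SLE$_{8/3}$. This path is defined by a growth
rule. The theorem says nothing about the self-avoiding walk weighted by its
length, which is conjectured to have the same limit.

Some questions are left open. For $\kappa>4$ we have proved only the
convergence of the driving function, because the last proof needs $u$ to be
large near the tip. For $\kappa<2$ the wedge is not convex, and the
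construction does not apply. Finally, we have not treated annulus SLE. When one
goes once around an annulus, the sides of the polygon turn through the angle
$4\pi/\kappa$. This explains the double and fourfold covers used in
\cite{Zhan}. An oblique explorer for annulus SLE$_\kappa$ would need a discrete
form of this rotation.

\end{document}
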